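\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\proof}{\noindent{\bf Proof\ \ }}
\newcommand{\eproof}{\hfill$\Box$\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Injectivity of harmonic quasi-isometries\\
without negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a harmonic quasi-isometric map between complete Riemannian planes
is a diffeomorphism when the target has no conjugate points. For planes of
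bounded geometry, with curvature of any sign, it is a bi-Lipschitz
diffeomorphism as soon as it is Lipschitz and has degree $\pm1$. In particular,
the Schoen--Yau injectivity theorem holds for all metrics on closed surfaces.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Our main theorem removes the curvature pinching from the injectivity theorem of
Benoist and Hulin \cite{BH}.

\begin{theo}\label{th main}
Let $h:S_1\to S_2$ be a harmonic quasi-isometric map between Riemannian planes.

\noindent $a)$ If $S_2$ has no conjugate points, then $h$ is a diffeomorphism.

\noindent $b)$ If $S_1$ and $S_2$ have bounded geometry, and if $h$ is Lipschitz
and has degree $\pm1$, then $h$ is a bi-Lipschitz, hence quasi-conformal,
diffeomorphism.
\end{theo}

All our surfaces are connected and oriented. A {\it Riemannian plane} is a smooth
complete Riemannian surface diffeomorphic to $\RR^2$. It is a {\it Hadamard
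surface} if its curvature $K$ is non-positive. It has {\it bounded geometry} if,
for some $b>0$, one has $|K|\le b^2$ and the injectivity radius is at least $1/b$.
We call $h$ {\it quasi-isometric} when, for some $c\ge1$ and all $z,z'$,
\begin{equation}\label{eq qi}
c^{-1}d(z,z')-c\le d(h(z),h(z'))\le c\,d(z,z')+c .
\end{equation}
A continuous quasi-isometric map is proper, so that it has a degree.

Part $a)$ assumes no bound on the curvatures, and part $b)$ assumes nothing on
their sign. Here are two consequences.

\begin{cor}\label{cor hadamard}
Every harmonic quasi-isometric map between Hadamard surfaces is a
diffeomorphism. It is bi-Lipschitz if both curvatures are bounded below.
\end{cor}

\begin{cor}\label{cor closed}
Let $M_1$, $M_2$ be closed surfaces with arbitrary smooth Riemannian metrics.
Every harmonic map $M_1\to M_2$ which is homotopic to a diffeomorphism is a
diffeomorphism.
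\end{cor}

The proof of $a)$ also applies to maps that are not quasi-isometric. We denote by
$\overline S=S\cup\partial_\infty S$ the visual compactification of a Hadamard
surface $S$.

\begin{theo}\label{th infinity}
Let $h:S_1\to S_2$ be a harmonic map between Hadamard surfaces. If $h$ extends to
a continuous map $\overline S_1\to\overline S_2$ which induces a homeomorphism
$\partial_\infty S_1\to\partial_\infty S_2$, then $h$ is a diffeomorphism.
\end{theo}

\subsection{Some comments}

Benoist and Hulin prove in \cite{BH} that a harmonic quasi-isometric map is a
quasi-conformal diffeomorphism when both planes satisfy $-b^2\le K\le-a^2<0$.
For the hyperbolic disk $\DD$ this goes back to Li--Tam \cite{LT} and
Markovi\'c \cite{Mk}, and explicit dilatation bounds in that case were recently
given by Martin and Yao \cite{MY}. The theorem of \cite{BH} is contained in
Corollary \ref{cor hadamard}. We use none of these results.

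\medskip
With no hypothesis at all, Theorem \ref{th main} would be false. We will see that
injectivity fails in $b)$ if one drops either the degree condition or the
Lipschitz condition. We will also see that quasi-conformality fails without
bounded geometry, even when $S_1=\DD$ and $S_2$ has curvature $K\le-a^2<0$.
We do not know whether bounded geometry is needed for the injectivity in $b)$,
nor whether the Lipschitz condition is automatic there when $S_1=\DD$.

\medskip
For a target of non-positive curvature, Corollary \ref{cor closed} is the theorem
of Schoen--Yau \cite{SY} and Sampson \cite{Sa}. For arbitrary metrics, Jost and
Schoen \cite{JS} proved that {\it some} harmonic map in the homotopy class is a
diffeomorphism. Coron and H\'elein \cite{CH} proved that, in genus at least $2$, a
harmonic diffeomorphism is the only energy minimizer in its homotopy class.
Together with these results, Corollary \ref{cor closed} shows that, in genus at
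least $2$ and for any metrics, the homotopy class of a diffeomorphism contains
exactly one harmonic map. Martin's theorem \cite{Ma} on degree one harmonic maps
also allows arbitrary metrics, but its standing assumption is that the Jacobian
is non-negative. That sign condition is what has to be proved here.

\medskip
The proof of $a)$ adapts the nodal line argument of Kneser \cite{Kn}. The proof of
$b)$ is modelled on the classical way of showing that a minimal surface is a
graph, by moving a copy of it until a first contact; see \cite{Sc} and the
sliding method of \cite{BN}. Our minimal surface is Wolf's minimal suspension
\cite{Wo} of $h$, which lies in the product of $S_2$ with the tree of leaves of the
Hopf differential. Since a tree has no translations in general, we maximize
instead the distance in the tree between two points with the same image. The idea
of recentering the maps and passing to a limit surface of low regularity is
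borrowed from \cite{BH}.

\subsection{Plan of the paper}

Chapter \ref{sec background} collects facts on limits of surfaces, on the local
behaviour of harmonic maps and on the Hopf differential.

In Chapter \ref{sec sliding} we deduce Theorem \ref{th main}.$b$ from a local
comparison principle, and we derive the two corollaries.

In Chapter \ref{sec comparison} we prove this comparison principle.

In Chapter \ref{sec conjugate}, which is independent of Chapters
\ref{sec sliding} and \ref{sec comparison}, we prove Theorems \ref{th main}.$a$
and \ref{th infinity}.

Chapter \ref{sec examples} contains the three counterexamples.

\section{Background}\label{sec background}
\begin{quote}
The material of this chapter is essentially classical. We give it in a form
that applies to limits of surfaces with bounded geometry.
\end{quote}

\subsection{Admissible surfaces}

An {\it admissible surface} $S$ is a Riemann surface with a conformal metric
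$\sigma^2|dw|^2$ such that, in every chart, $\log\sigma$ is continuous and its
distributional Laplacian is a locally bounded function. Then $\sigma$ is
$C^{1,\alpha}$ for all $\alpha<1$. Smooth Riemannian surfaces are admissible. A map
$h$ from a Riemann surface $\Sigma$ to $S$ is {\it harmonic} if it is $C^2$ and
satisfies, in charts,
\begin{equation}\label{eq harmonic}
h_{z\bar z}+2\,\Big(\frac{\sigma_w}{\sigma}\circ h\Big)\,h_z\,h_{\bar z}=0 .
\end{equation}
We write $J$ for the Jacobian of $h$, and $\Delta$ for the Euclidean Laplacian.

\begin{lemma}\label{lem limit}
Let $h_n:S_{1,n}\to S_{2,n}$ be $c$-Lipschitz, $c$-quasi-isometric harmonic maps
of degree $1$ between planes of bounded geometry, with $b$ and $c$ independent of
$n$. Let $z_n\in S_{1,n}$. After extraction, the pointed surfaces $(S_{1,n},z_n)$
and $(S_{2,n},h_n(z_n))$ converge to complete admissible surfaces
$(\Sigma,z_\infty)$ and $(S,p)$, and $h_n$ converges in $C^1_{\rm loc}$ to a
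harmonic $c$-quasi-isometric map $h_\infty:\Sigma\to S$ of degree $1$.
\end{lemma}

\proof
The Cheeger--Gromov theorem \cite[Chapter 11]{Pe} gives pointed $C^{1,\alpha}$
limits. This means that larger and larger domains of the limit embed in the
$n$-th surface, that their images contain larger and larger balls around the base
point, and that the pulled back metrics converge in $C^{1,\alpha}_{\rm loc}$. We
may assume that these embeddings preserve orientation. Isothermal charts can be
chosen to converge in $C^2$. In such charts $\Delta\log\sigma_n=-K_n\sigma_n^2$ is
locally uniformly bounded, so the limits are admissible.

By \eqref{eq harmonic}, the functions $\Delta h_n$ are locally uniformly bounded.
Hence $(h_n)$ is bounded in $C^{1,\alpha}_{\rm loc}$ and subconverges in
$C^1_{\rm loc}$ to a weak solution $h_\infty$ of \eqref{eq harmonic}, which is $C^2$
by Schauder theory and satisfies \eqref{eq qi}. Finally
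$d(h_n(z),h_n(z_n))\ge1$ whenever $d(z,z_n)\ge c(c+1)$. So all the degrees can be
computed on a ball of fixed radius, and they pass to the limit.
\eproof

The limit surfaces need not be simply connected.

\subsection{Local behaviour of harmonic maps}

We will use the Hartman--Wintner theorem; see \cite{HW} or \cite[Chapter 7]{Sz}.

\begin{lemma}\label{lem hw}
Let $u$ be a $C^1$ map from a neighbourhood of $0\in\CC$ to $\RR^d$, with
$u(0)=0$, whose distributional Laplacian is a function satisfying
$|\Delta u|\le C(|u|+|\nabla u|)$. Then either $u\equiv0$ near $0$, or there are
an integer $k\ge1$ and $a\in\CC^d\setminus\{0\}$ such that
$$
u=\re(az^k)+o(|z|^k)\quad\mbox{and}\quad
\nabla u=\nabla\re(az^k)+o(|z|^{k-1}).
$$
\end{lemma}

Let $h:\Sigma\to S$ be a non-constant harmonic map to an admissible surface. By
Lemma \ref{lem hw} and connectedness, $h$ is nowhere locally constant. In charts
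centered at a point of $\Sigma$ and at its image, one thus has
\begin{equation}\label{eq expansion}
h(z)=L(z^k)+o(|z|^k),
\end{equation}
where $L:\CC\to\CC$ is a non-zero $\RR$-linear map, and this expansion can be
differentiated once. We call the point {\it degenerate} if $L$ has rank one, and
{\it nondegenerate} if $L$ is invertible. In the latter case $J$ does not vanish
on a punctured neighbourhood of the point, and $h$ restricts to a $k$-fold
covering from a connected punctured neighbourhood onto a punctured disk.

Degenerate points will be studied through the distance to a geodesic.

\begin{lemma}\label{lem geodesic}
Let $S$ be admissible, $p\in S$, and let $\ell\subset T_pS$ be a line. There is a
$C^1$ function $s$ near $p$, with $s(p)=0$ and $\ker ds(p)=\ell$, such that every
harmonic map $h$ with values near $p$ satisfies
$$
|\Delta(s\circ h)|\le C\,|\nabla h|^2\,|s\circ h| .
$$
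When $S$ is smooth, one can take the signed distance to the geodesic tangent to
$\ell$.
\end{lemma}

\proof
Assume first that $S$ is smooth, with $|K|\le b^2$ near $p$. In Fermi coordinates
the metric is $ds^2+G^2dt^2$, where $G_{ss}=-KG$, and $G=1$, $G_s=0$ for $s=0$. The
Hessian of $s$ has eigenvalues $0$ and $G_s/G$, so its norm is at most $2b^2|s|$
for $|s|\le1/b$. The chain rule gives the inequality.

In general, mollify $\log\sigma$. This gives smooth metrics with uniformly bounded
curvature which converge in $C^1$. Their geodesics have uniformly bounded
Euclidean curvature, so there are no short geodesic loops, and the corresponding
functions $s_n$ are defined on a fixed neighbourhood of $p$. They are bounded in
$C^2$, hence subconverge in $C^1$ to a function $s$. The tension field of $h$ for
the $n$-th metric tends to $0$ locally uniformly. Thus
$|\Delta(s_n\circ h)|\le C|\nabla h|^2|s_n\circ h|+o(1)$, and we let $n\to\infty$.
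\eproof

The next lemma is a version of the Lewy--Heinz theorem; compare \cite{Ma}.

\begin{lemma}\label{lem lewy}
Let $h:\Sigma\to S$ be a proper harmonic map of degree $\pm1$ to an admissible
surface. If all points are nondegenerate, or if $J$ does not change sign, then
$h$ is a diffeomorphism.
\end{lemma}

\proof
If all points are nondegenerate, the zeros of $J$ are isolated, so $J$ has
constant sign elsewhere. The local degrees $\pm k$ all have this sign and add up
to $\pm1$ on each fibre. Hence $h$ is bijective and $k=1$ everywhere.

Assume now that $J$ does not change sign, and consider a degenerate point. Rotate
the target chart so that $L(z^k)=\re(az^k)$, and take $s$ as in Lemma
\ref{lem geodesic} with $\ell=\RR$. Then $(\re w,s)$ is a $C^1$ chart and
$s\circ h=o(|z|^k)$. If $s\circ h$ does not vanish near $0$, Lemma \ref{lem hw}
gives it a leading term $\re(a'z^n)$ with $n>k$. The Jacobian of
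$(\re h,s\circ h)$ is then
$$
\pm\,kn\,\im\big(a\,z^{k-1}\,\overline{a'z^{n-1}}\big)+o(|z|^{k+n-2}),
$$
which changes sign. Therefore $s\circ h$, and with it $J$, vanishes near $0$. This
shows that the set of degenerate points is open. So is its complement, which is
not empty since the degree is not zero. Hence all points are nondegenerate.
\eproof

\subsection{The Hopf differential and its leaves}

The Hopf differential of a harmonic map $h$ is the holomorphic quadratic
differential
$$
\Phi=4\,(\sigma^2\circ h)\,h_z\overline{h_{\bar z}}\,dz^2
=\big(\|h_x\|^2-\|h_y\|^2-2i\langle h_x,h_y\rangle\big)\,dz^2 .
$$
It satisfies $|\Phi|\le\|Dh\|^2$. If $\Phi\equiv0$, the maps $L$ in
\eqref{eq expansion} are similarities, so all points are nondegenerate. We assume
in this section that $\Phi\not\equiv0$.

Away from the zeros of $\Phi$ there are {\it natural coordinates} $\zeta=x+iy$, in
which $\Phi=d\zeta^2$, that is
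\begin{equation}\label{eq natural}
\|h_x\|^2=1+\|h_y\|^2\quad\mbox{and}\quad\langle h_x,h_y\rangle=0 .
\end{equation}
In particular $(h,y)$ is an immersion in $S\times\RR$. A {\it box} is an open set
that a natural coordinate maps bijectively onto a rectangle with sides parallel
to the axes. The {\it leaves} are the maximal curves in $\{\Phi\ne0\}$ along which
$dy=0$.

\begin{defi}\label{def leaf}
A leaf distance is a continuous pseudo-distance $\tau$ on $\Sigma$ with the
following two properties.

\noindent $i)$ For any four points $z_i$, setting $\tau_{ij}=\tau(z_i,z_j)$, the two
largest of the three sums $\tau_{12}+\tau_{34}$, $\tau_{13}+\tau_{24}$,
$\tau_{14}+\tau_{23}$ are equal.

\noindent $ii)$ Every point where $\Phi\ne0$ lies in a box on which
$\tau(z,z')=|y(z)-y(z')|$.
\end{defi}

\begin{lemma}\label{lem tree}
If $\Sigma$ is diffeomorphic to $\RR^2$, there is a leaf distance $\tau$ for which
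the formula in $ii)$ holds on every box, and such that, for every path $\kappa$
from $z$ to $z'$,
\begin{equation}\label{eq length}
\tau(z,z')\le\int_\kappa|\Phi|^{1/2}.
\end{equation}
\end{lemma}

\proof
This is the distance in the tree of leaves \cite{St,Wo}. We recall the argument,
since the flat metric $|\Phi|$ may be incomplete.

No leaf is closed, and no leaf meets a vertical segment twice. Otherwise some
disk would have a boundary which is geodesic for $|\Phi|$ except for at most two
corners, of exterior angle $\pm\pi/2$. The Gauss--Bonnet formula forbids this,
since the zeros of $\Phi$ are cone points of angle larger than $2\pi$.

Discard the countably many leaves that end at a zero. Each remaining leaf crosses
each box at most once. A zero has a neighbourhood made of the zero itself,
finitely many boxes and pieces of discarded leaves. Hence each remaining leaf is
a properly embedded line, and cuts $\Sigma$ into two components. Since holonomy
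preserves $|dy|$, the set of these leaves carries a measure which is given by
$|dy|$ on the leaves crossing any vertical segment.

Let $\tau(z,z')$ be the measure of the set of leaves that separate $z$ from $z'$.
This is a pseudo-distance, equal to $|y(z)-y(z')|$ on every box. A separating
leaf meets $\kappa$, which gives \eqref{eq length} and the continuity of $\tau$.
The leaves being disjoint, at most one of the three partitions of four points
into two pairs is realized by a leaf. Say that it is $\{z_1,z_2\},\{z_3,z_4\}$, and
that it is realized by a set of measure $\lambda\ge0$. The other leaves
contribute equally to the three sums, which are thus of the form $A$,
$A+2\lambda$, $A+2\lambda$.
\eproof

\begin{defi}\label{def height}
A height function for $h$ is a continuous function $f$ such that, near each point
$z_0$ where $\Phi\neq0$, one has $f-f(z_0)=y$ or $f-f(z_0)=|y|$ for some natural
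coordinate $x+iy$ vanishing at $z_0$.
\end{defi}

Such a function satisfies $|\nabla f|=|\Phi|^{1/2}$ almost everywhere. With the
notation of \eqref{eq expansion}, it follows that
\begin{equation}\label{eq height}
|\nabla f|=O(|z|^{k-1})\quad\mbox{and}\quad f(z)-f(0)=O(|z|^k).
\end{equation}

\begin{lemma}\label{lem height}
Let $\tau$ be a leaf distance.

\noindent $a)$ For every $q\in\Sigma$, the function $\tau(\cdot,q)$ is a height
function.

\noindent $b)$ If $m:=\tau(z_0,z_0')>0$ then, for $z$ near $z_0$ and $z'$ near
$z_0'$,
$$
\tau(z,z')+m=\tau(z,z_0')+\tau(z_0,z').
$$
\end{lemma}

\proof
$a)$ On a box as in $ii)$, one has $\tau(\cdot,q)=F(y)$ with $F$ $1$-Lipschitz. For
$y_1<y<y_2$, property $i)$ reads
$$
F(y)=\max\big(F(y_1)-(y-y_1),\;F(y_2)-(y_2-y)\big).
$$
$b)$ The two sides are two of the three sums in $i)$, and are close to $2m$. The
third sum $\tau(z,z_0)+\tau(z',z_0')$ is close to $0$.
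\eproof

\section{Sliding along the tree of leaves}\label{sec sliding}
\begin{quote}
We prove Theorem \ref{th main}.$b$ by maximizing the leaf distance between two
points with the same image.
\end{quote}

\subsection{An injectivity criterion}

The key statement is the following. Throughout, a prime denotes a second object,
never a derivative.

\begin{prop}\label{prop comparison}
Let $h,h'$ be harmonic maps from a disk centered at $0\in\CC$ to an admissible
surface, with $h(0)=h'(0)$ and with Hopf differentials not identically zero. Let
$f,f'$ be height functions for $h,h'$ that vanish at $0$. Assume that
\begin{equation}\label{eq below}
h(z)=h'(z')\ \Longrightarrow\ f(z)+f'(z')\le0 .
\end{equation}
$a)$ The point $0$ is nondegenerate for both $h$ and $h'$.

\noindent $b)$ For every $z$ near $0$ there is $z'$ with $h(z)=h'(z')$ and
$f(z)+f'(z')=0$.
\end{prop}

Proposition \ref{prop comparison} will be proved in Chapter \ref{sec comparison}.
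Here is its global form.

\begin{prop}\label{prop criterion}
Let $h:\Sigma\to S$ be a proper harmonic map of degree $\pm1$ to an admissible
surface, with $\Phi\not\equiv0$. If some leaf distance $\tau$ attains its maximum
on the set $Z=\{(z,z')\mid h(z)=h(z')\}$, then $h$ is a diffeomorphism.
\end{prop}

\proof
Let $m\ge0$ be this maximum.

Assume that $m=0$. On a small box the immersion $(h,y)$ is injective, and
$h(z)=h(z')$ implies $|y(z)-y(z')|=\tau(z,z')=0$. So $h$ is locally injective on
the connected set $\{\Phi\neq0\}$. There it either preserves orientation
everywhere or reverses it everywhere. Hence $J$ does not change sign, and Lemma
\ref{lem lewy} applies.

Assume that $m>0$. Let $A$ be the set of points $z$ for which there is $z'$ with
$(z,z')\in Z$ and $\tau(z,z')=m$. It is not empty, and it is closed because $h$ is
proper. Let $z_0\in A$ and let $z_0'$ be such a partner. By Lemma
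\ref{lem height}, $f=\tau(\cdot,z_0')-m$ and $f'=\tau(z_0,\cdot)-m$ are height
functions, and
$$
f(z)+f'(z')=\tau(z,z')-m
$$
near $(z_0,z_0')$. So Proposition \ref{prop comparison} applies to the germs of $h$
at $z_0$ and $z_0'$. It shows that $z_0$ is nondegenerate and interior to $A$. Thus
$A=\Sigma$, all points are nondegenerate, and Lemma \ref{lem lewy} applies again.
\eproof

\subsection{Planes with bounded geometry}

\noindent{\bf Proof of Theorem \ref{th main}.$b$\ \ }
We may assume that $h$ has degree $1$, and is $c$-Lipschitz and
$c$-quasi-isometric.

\medskip
{\bf First step\ \ } The map $h$ is a diffeomorphism.

\noindent
If $\Phi\equiv0$, this follows from Lemma \ref{lem lewy}. Otherwise let $\tau$ be
given by Lemma \ref{lem tree}. By \eqref{eq length}, one has $\tau\le c\,d$.
Hence, by \eqref{eq qi}, the number
$$
m:=\lim_{\eps\to0}\ \sup\{\tau(z,z')\mid d(h(z),h(z'))\le\eps\}
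$$
is finite. If $m=0$, then $\tau$ vanishes on $Z$ and Proposition
\ref{prop criterion} concludes.

Suppose that $m>0$. Choose $z_n,z_n'$ with $d(h(z_n),h(z_n'))\to0$ and
$\tau(z_n,z_n')\to m$. Lemma \ref{lem limit}, applied to $h$ with base points
$z_n$, gives a proper harmonic map $h_\infty:\Sigma\to S$ of degree $1$. The
distances $d(z_n,z'_n)$ are bounded and $\tau$ is Lipschitz. After extraction,
$z_n'$ thus converges to a point $z'_\infty\in\Sigma$, and the pull-backs of $\tau$
converge locally uniformly to a pseudo-distance $\tau_\infty$ on $\Sigma$. One has
\begin{equation}\label{eq pair}
h_\infty(z_\infty)=h_\infty(z'_\infty)\quad\mbox{and}\quad
\tau_\infty(z_\infty,z'_\infty)=m .
\end{equation}
The Hopf differentials converge locally uniformly to the Hopf differential
$\Phi_\infty$ of $h_\infty$. Inequality \eqref{eq length} passes to the limit, so
that $\Phi_\infty\not\equiv0$. Property $i)$ of Definition \ref{def leaf} passes to
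the limit too. Near a point where $\Phi_\infty\ne0$, the natural coordinates can
be chosen to converge, and a fixed neighbourhood of the point is contained in a
box for all large $n$. Since $\tau=|y-y'|$ on every box of $S_1$, property $ii)$
holds for $\tau_\infty$. So $\tau_\infty$ is a leaf distance.

By the definition of $m$, one has $\tau_\infty(z,z')\le m$ whenever
$h_\infty(z)=h_\infty(z')$, and this bound is attained by \eqref{eq pair}.
Proposition \ref{prop criterion} shows that $h_\infty$ is injective. This
contradicts \eqref{eq pair}.

\medskip
{\bf Second step\ \ } One has $J\ge j$ for a constant $j=j(b,c)>0$.

\noindent
Otherwise there are maps $h_n$ and points $z_n$ as in Lemma \ref{lem limit} whose
Jacobians satisfy $J_n(z_n)\to0$. By the first step, $J_n>0$. The limit map
$h_\infty$ is proper, has degree $1$, and its Jacobian is non-negative and vanishes
at $z_\infty$. This contradicts Lemma \ref{lem lewy}.

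\medskip
It follows that $h^{-1}$ is $(c/j)$-Lipschitz.
\eproof

\subsection{Hadamard surfaces and closed surfaces}

\noindent{\bf Proof of Corollary \ref{cor hadamard} using Theorem
\ref{th main}\ \ }
A Hadamard surface has no conjugate points and infinite injectivity radius. By
Theorem \ref{th main}.$a$, the map $h$ is a diffeomorphism, so it has degree
$\pm1$. Assume that both curvatures are at least $-b^2$. Cheng's estimate
\cite{Ch} states that $\|Dh(z)\|\le C(b)R$ whenever
$h(B(z,1))\subset B(h(z),R)$. Hence $h$ is Lipschitz, and Theorem
\ref{th main}.$b$ applies.
\eproof

\noindent{\bf Proof of Corollary \ref{cor closed}\ \ }
In genus $0$ one has $\Phi\equiv0$, and Lemma \ref{lem lewy} applies. Otherwise
the universal covers are planes of bounded geometry. The lifted map is Lipschitz,
and is joined to a bi-Lipschitz diffeomorphism by a homotopy with tracks of
bounded diameter. So it is quasi-isometric of degree $\pm1$, and it is a
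diffeomorphism by Theorem \ref{th main}.$b$. The original map is then a covering
of degree $\pm1$.
\eproof

\section{The comparison principle}\label{sec comparison}
\begin{quote}
We prove Proposition \ref{prop comparison}. Its hypothesis says that, in
$S\times\RR$, the piecewise minimal surface $(h,f)$ lies below $(h',-f')$.
\end{quote}

\noindent
We fix a chart of $S$ centered at $h(0)$, with $\sigma(0)=1$, and we denote by
$(L,k)$ and $(L',k')$ the data in \eqref{eq expansion} for $h$ and $h'$.

\subsection{Degenerate points}

\begin{lemma}\label{lem sector}
Assume that $L$ has image $\RR$, and let $s$ be given by Lemma \ref{lem geodesic}
for $\ell=\RR$. Then some sector with vertex $0$ is parametrized by a half-disk
$\{|\zeta|<r,\ \im\zeta>0\}$ in such a way that
$$
f=\im\zeta,\qquad h=\re\zeta+o(|\zeta|),
$$
and that either $s\circ h\equiv0$, or $s\circ h=\re(a\zeta^\mu)+o(|\zeta|^\mu)$ with
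$a\neq0$ and $\mu>1$.
\end{lemma}

\proof
After a linear change of $z$, one has $L(z^k)=\re(z^k)$. Then
$\Phi=k^2z^{2k-2}(1+o(1))\,dz^2$. After a further holomorphic change, tangent to
the identity, one has $\Phi=d\zeta^2$ with $\zeta=x+iy=z^k$. Each of the $2k$
sectors forming the set $\{y\neq0\}$ is a half-disk in the coordinate $\zeta$.

On such a sector, $f$ is a convex function of $y$ alone, with slopes $\pm1$, which
tends to $0$ with $y$. After shrinking the disk, $f=\pm|y|$ on each sector.
Definition \ref{def height} does not allow the minus sign on two adjacent
sectors. We choose a sector with the plus sign, and replace $\zeta$ by $\bar\zeta$
if $y<0$ there. The last assertion follows from Lemmas \ref{lem geodesic} and
\ref{lem hw}, since $s\circ h=o(|z|^k)$.
\eproof

We will use the Poincar\'e--Miranda theorem: a continuous map from a closed
rectangle to $\RR^2$ has a zero if its first component has opposite signs on the
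two vertical sides, and its second component has opposite signs on the two
horizontal sides. With strict signs, this condition is stable under small uniform
perturbations.

\medskip
\noindent{\bf Proof of Proposition \ref{prop comparison}.$a$\ \ }
Suppose for instance that $0$ is degenerate for $h$. Rotate the target chart so
that $L$ has image $\RR$, and regard $h$ and $f$ as functions of $\zeta$ on the
half-disk of Lemma \ref{lem sector}. We will contradict \eqref{eq below}.

\medskip
{\bf First case\ \ } The image of $L'$ is not $\RR$.

\noindent
Choose a path $(z'_\lambda)_{0\le\lambda\le1}$ in $\CC$ such that
$\im L'((z'_\lambda)^{k'})$ has strictly opposite signs at its two ends. Let $R>0$.
As $\eps\to0$,
$$
\eps^{-1}\big(h(\eps(x+iR))-h'(\eps^{1/k'}z'_\lambda)\big)\ \longrightarrow\
x-L'((z'_\lambda)^{k'})
$$
uniformly for $(x,\lambda)\in[-R,R]\times[0,1]$. If $R$ is large, the limit
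satisfies the Poincar\'e--Miranda condition, so the left-hand side has a zero for
small $\eps$. At this zero $f=\eps R$, while $|f'|\le C\eps$ by \eqref{eq height},
with $C$ independent of $R$. For $R>C$, this contradicts \eqref{eq below}.

\medskip
{\bf Second case\ \ } The image of $L'$ is $\RR$.

\noindent
Apply Lemma \ref{lem sector} to $h'$ too, with the same function $s$. Since $f$ and
$f'$ are positive on the half-disks, it suffices to find $\zeta,\zeta'$ there with
$h(\zeta)=h'(\zeta')$. We use the chart $(\re w,s)$, and set $u=s\circ h$ and
$u'=s\circ h'$. If $u$ and $u'$ both vanish identically, we only need zeros of
$\re h$ and of $\re h'$, and these exist by the intermediate value theorem.

Otherwise, let $\mu>1$ be the smaller of the exponents of $u$ and $u'$. Then
$$
u=P+o(|\zeta|^\mu),\quad u'=P'+o(|\zeta|^\mu),\quad
P=\re(a\zeta^\mu),\quad P'=\re(a'\zeta^\mu),
$$
with $(a,a')\ne(0,0)$. We claim that the function
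$$
Q(x,y,y')=P(x+iy)-P'(x+iy'),\qquad x\in\RR,\ y>0,\ y'>0,
$$
takes both signs. If $a\neq a'$, this already happens for $y=y'$, because the
argument of $\zeta^\mu$ ranges over an interval of length $\mu\pi>\pi$. If $a=a'$,
then $Q$ is antisymmetric in $(y,y')$. It is not zero, because the harmonic
function $P$ is not affine and so cannot depend on $x$ alone.

Hence there are paths $\zeta_\lambda,\zeta'_\lambda$ in the open upper half-plane,
with $\re\zeta_\lambda=\re\zeta'_\lambda$, such that
$P(\zeta_\lambda)-P'(\zeta'_\lambda)$ is negative for $\lambda=0$ and positive for
$\lambda=1$. Choose $\delta>0$ such that these signs persist when $\zeta_\lambda$ is
replaced by $\zeta_\lambda+x$ with $x\in[-\delta,\delta]$. Setting
$\zeta=\eps(\zeta_\lambda+x)$ and $\zeta'=\eps\zeta'_\lambda$, we have
$$
\Big(\frac{\re h(\zeta)-\re h'(\zeta')}{\eps},\
\frac{u(\zeta)-u'(\zeta')}{\eps^\mu}\Big)\ \longrightarrow\
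\big(x,\ P(\zeta_\lambda+x)-P'(\zeta'_\lambda)\big)
$$
uniformly on $[-\delta,\delta]\times[0,1]$. By the Poincar\'e--Miranda theorem, the
left-hand side has a zero for small $\eps$. There $h(\zeta)=h'(\zeta')$.
\eproof

\subsection{Nondegenerate points}

\noindent{\bf Proof of Proposition \ref{prop comparison}.$b$\ \ }
By $a)$, the maps $h$ and $h'$ are branched coverings of degrees $k$ and $k'$ over a
small disk. Let $N=kk'$. There are a disk $B$ centered at $0$, and continuous maps
$\psi,\psi'$ from $B$ onto neighbourhoods of $0$, which fix $0$, are local
diffeomorphisms on $B^*=B\setminus\{0\}$, and satisfy
$$
h(\psi(t))=h'(\psi'(t))=t^N .
$$
Let $F=f\circ\psi$, $F'=f'\circ\psi'$ and $v=F+F'$. We know that $v\le0$ and
$v(0)=0$, and it is enough to prove that $v\equiv0$.

Let $\rho^2|dt|^2$ be the pull-back of the metric of $S$ by $t\mapsto t^N$. As $L$ is
invertible, one has $\|(Dh)^{-1}\|=O(|z|^{1-k})$, and similarly for $h'$. By
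\eqref{eq height}, the Euclidean gradients therefore satisfy
\begin{equation}\label{eq slope}
|\nabla F|\le C\rho\quad\mbox{and}\quad|\nabla F'|\le C\rho .
\end{equation}
In particular $F$ and $F'$ are Lipschitz on $B$.

Introduce the field $A(t,\xi)=(1+\rho(t)^{-2}|\xi|^2)^{-1/2}\,\xi$ of the minimal
surface equation. We may assume that the Hopf differentials vanish nowhere but
possibly at $0$. Let $x+iy$ be a natural coordinate for $h$ near a point of
$\psi(B^*)$, and set $X=x\circ\psi$, $Y=y\circ\psi$. By \eqref{eq natural}, the
vectors $\nabla X$ and $\nabla Y$ are orthogonal, with norms $\rho/\|h_x\|$ and
$\rho/\|h_y\|$, and
$$
|A(t,\nabla Y)|=\rho\,(1+\|h_y\|^2)^{-1/2}=|\nabla X| .
$$
So $A(t,\nabla Y)$ is obtained from $\nabla X$ by a quarter turn, and is divergence
free. Since $A(t,\xi)$ is odd in $\xi$ and $A(t,\xi)\cdot\xi\ge0$, the divergence
of $A(t,\nabla|Y|)$ is a non-negative measure carried by the curve $\{Y=0\}$.
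Locally, $F$ is equal to $Y$ or $|Y|$ up to a constant. Hence, weakly on $B^*$,
$$
\dv A(t,\nabla F)\ge0\quad\mbox{and, likewise,}\quad\dv A(t,\nabla F')\ge0 .
$$
Now write
$$
A(t,\nabla F)+A(t,\nabla F')=A(t,\nabla F)-A(t,-\nabla F')=M(t)\nabla v,
$$
where $M(t)$ is the mean value of $D_\xi A(t,\cdot)$ on the segment
$[-\nabla F',\nabla F]$. By \eqref{eq slope}, this measurable symmetric matrix has
its eigenvalues in $[(1+C^2)^{-3/2},1]$. The inequality $\dv(M\nabla v)\ge0$ holds
on $B^*$. It extends to $B$ by a cut-off argument, since $M\nabla v$ is bounded.

Thus $v$ is a weak subsolution of a uniformly elliptic equation in divergence
form, and it attains its maximum at an interior point. By the strong maximum
principle \cite[Theorem 8.19]{GT}, it is constant.
\eproof

The proof of Theorem \ref{th main}.$b$ is now complete.

\section{Targets without conjugate points}\label{sec conjugate}
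\begin{quote}
Without curvature bounds we cannot pass to a limit. We study instead the
preimages of geodesics, and prove Theorems \ref{th main}.$a$ and
\ref{th infinity}.
\end{quote}

\noindent
In this chapter $S$ is a Riemannian plane without conjugate points. Its
exponential maps are diffeomorphisms. Hence every complete unit speed geodesic,
or {\it line}, is minimizing and bounds two convex half-planes, and two distinct
lines meet at most once. We let $\Sigma$ be a Riemann surface diffeomorphic to
$\RR^2$, and $h:\Sigma\to S$ be a proper harmonic map.

\subsection{Preimages of lines}

\begin{lemma}\label{lem nodal}
Let $\gamma$ be a line and $N=h^{-1}(\gamma)$.

\noindent $a)$ Near a point $z\in N$, the set $N$ consists of $2n$ arcs issuing from
$z$, with $n\ge1$, and the sectors between them are sent alternately to the two
sides of $\gamma$. One has $n\geq2$ if the image of $Dh(z)$ is tangent to $\gamma$.

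\noindent $b)$ No component of $\Sigma\setminus N$ is relatively compact.
\end{lemma}

\proof
$a)$ Let $s$ be the signed distance to $\gamma$ near $h(z)$. Lemma \ref{lem hw}
applies to the smooth function $u=s\circ h$. If $u$ has a leading term
$\re(az^n)$ then, in polar coordinates, $r^{-n}u$ is smooth up to $r=0$, where it
has $2n$ simple zeros. The implicit function theorem gives the description of
$N$. It remains to exclude that $u$ vanishes near $z$. By what precedes, the
interior of $N$ is closed, so we would have $N=\Sigma$. Then $\gamma^{-1}\circ h$
would be a proper harmonic function on a surface with one end. It would have a
maximum or a minimum, which is absurd.

$b)$ Let $\Omega$ be such a component. Then $h(\partial\Omega)\subset\gamma$, and
$h(\Omega)$ lies in an open half-plane bounded by $\gamma$. Choose $q\in\gamma$ such
that $h(\partial\Omega)$ lies on one open ray from $q$, and let
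$\theta\in[0,\pi]$ be the angle at $q$ measured from this ray. The function
$\theta\circ h$ is continuous on $\overline\Omega$, zero on $\partial\Omega$ and
positive on $\Omega$, so it is maximal at some $z\in\Omega$. Then $h(\Omega)$ lies
in a closed half-plane bounded by the line through $q$ and $h(z)$. This
contradicts $a)$ for that line.
\eproof

\begin{prop}\label{prop fold}
Assume that $h$ is not a diffeomorphism. Then there exist two distinct lines
$\gamma,\gamma'$ with $\gamma(0)=\gamma'(0)$, a compact set $E\subset\Sigma$ and,
for all large $t$, two points $z_t,z'_t\in h^{-1}(\gamma(t))$ with the following
property. The image under $h$ of any path from $z_t$ to $z'_t$ in
$\Sigma\setminus E$ meets $\gamma'$.
\end{prop}

\proof
A proper local diffeomorphism onto a plane is a diffeomorphism, so $J$ vanishes at
some point $z_0$. Let $\gamma$ be a line through $h(z_0)$ to which the image of
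$Dh(z_0)$ is tangent. By Lemma \ref{lem nodal}, the closed set $N=h^{-1}(\gamma)$ is
a locally finite graph with no end points and no cycles, and at least four edges
issue from $z_0$. So $N$ contains four proper rays that meet only at their origin
$z_0$. Along each of them $h$ tends to one end of $\gamma$. Two of them, $\alpha$
and $\alpha'$, give the same end. We parametrize $\gamma$ so that this end is
$t=+\infty$, and so that $h(\alpha\cup\alpha')$ is contained in
$\gamma^+:=\{\gamma(t)\mid t>0\}$. For large $t$, pick $z_t\in\alpha$ and
$z_t'\in\alpha'$ with image $\gamma(t)$.

The proper curve $\alpha\cup\alpha'$ cuts $\Sigma$ into two topological half-planes
$U_1$ and $U_2$. Each of them contains one of the sectors at $z_0$, and one of them
contains two adjacent sectors. Hence there are points $p_i\in U_i$ whose images
lie strictly on the same side of $\gamma$. Rotate $\gamma$ slightly about
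$\gamma(0)$, moving $\gamma^+$ towards this side. We get a line $\gamma'$ that
strictly separates $\gamma^+$ from both points $h(p_i)$.

Let $W_i$ be the component of $\Sigma\setminus h^{-1}(\gamma')$ that contains $p_i$.
It avoids $\alpha\cup\alpha'$, so $W_i\subset U_i$. By Lemma \ref{lem nodal}.$b$, it
is not relatively compact. Let $E$ be the union of two paths that join $z_0$ to
$p_i$ in $\overline U_i$.

A path from $z_t$ to $z_t'$ in $\Sigma\setminus E$ contains a simple arc $\kappa$
from $\alpha$ to $\alpha'$ whose interior lies in one of the $U_i$. This arc cuts
off from $\overline U_i$ a compact disk that contains $z_0$. The disk also contains
$p_i$, since $\kappa$ avoids $E$. The connected set $W_i$ must leave the disk, so it
meets $\kappa$. The image of our path thus has points on both sides of $\gamma'$.
\eproof

\noindent{\bf Proof of Theorem \ref{th infinity}\ \ }
The map $h$ is proper. If it is not a diffeomorphism, apply Proposition
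\ref{prop fold}. As $t\to\infty$, both $z_t$ and $z'_t$ converge to the unique point
$\xi\in\partial_\infty S_1$ that is sent to $\gamma(+\infty)$. Identify
$\overline S_1$ with a closed Euclidean disk. The segments $[z_t,z'_t]$ converge to
$\xi$, so they eventually avoid $E$, and their images converge to
$\gamma(+\infty)$. This point is not in the closure of $\gamma'$, a contradiction.
\eproof

\subsection{Divergence of lines}

The next lemma is obvious for Hadamard surfaces. When the curvature is bounded
below, it follows from Green's divergence theorem \cite{Gr}; see
\cite[Section 7]{BM} for related questions. We need it without any curvature
bound.

\begin{lemma}\label{lem divergence}
Let $\gamma,\gamma'$ be distinct lines of $S$ with $\gamma(0)=\gamma'(0)$. Then
$d(\gamma(t),\gamma')$ is unbounded as $t\to+\infty$.
\end{lemma}

\proof
Suppose that it is at most $D/2$ for all large $t$. Then
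$d(\gamma(t),\gamma'(\pm t))\le D$ for one of the signs, and for only one if $t>D$.
So the sign is eventually constant, and we may assume that it is $+$. In polar
coordinates at $\gamma(0)$ the metric is $dr^2+j(r,\theta)^2d\theta^2$, and the two
positive rays are $\theta=0$ and $\theta=\theta_0$, with $0<\theta_0<\pi$. Let
$R_t=[t,t+1]\times[0,\theta_0]$.

We first bound the area of $R_t$ for large $t$. The geodesic segment $I_t$ from
$\gamma(t)$ to $\gamma'(t)$ lies in the convex sector $0\le\theta\le\theta_0$ and in
the annulus $|r-t|\le D$. So $R_t$ is contained in the geodesic quadrilateral $T$
bounded by $\gamma$, $\gamma'$, $I_{t-D-1}$ and $I_{t+D+2}$, whose perimeter is at
most $\ell=6D+6$. Santal\'o's formula \cite{San} reads
$$
2\pi\,{\rm Area}(T)=\int_{\partial T}\int_0^\pi
l(p,\vartheta)\sin\vartheta\,d\vartheta\,dp,
$$
where $l(p,\vartheta)$ is the length of the chord entering $T$ at $p$ with angle
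$\vartheta$. Chords are minimizing, so $l\le\ell$. Therefore
$\iint_{R_t}j\,dr\,d\theta\le\ell^2/\pi$.

Next, extend the ray of angle $\theta$ to a line, and let $j_1(\cdot,\theta)$ be the
solution of the scalar Jacobi equation along it with $j_1=0$ and
$\partial_rj_1=1$ at $r=-1$. It is positive for $r>-1$. The Wronskian of $j$ and
$j_1$ is constant, so that $\partial_r(j_1/j)=-j_1(0,\theta)\,j^{-2}$ and
$$
\int_1^\infty j^{-2}\,dr\le\frac{j_1(1,\theta)}{j_1(0,\theta)\,j(1,\theta)} .
$$
The right-hand side is continuous in $\theta$. Hence
$\iint_{R_t}j^{-2}\,dr\,d\theta\to0$ as $t\to\infty$. H\"older's inequality now
gives the contradiction
$$
\theta_0=\iint_{R_t}dr\,d\theta\le
\Big(\iint_{R_t}j\,dr\,d\theta\Big)^{2/3}
\Big(\iint_{R_t}j^{-2}\,dr\,d\theta\Big)^{1/3}\longrightarrow0 .
$$
\eproof

\noindent{\bf Proof of Theorem \ref{th main}.$a$\ \ }
If $h$ is not a diffeomorphism, apply Proposition \ref{prop fold}. By
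\eqref{eq qi}, a minimizing geodesic from $z_t$ to $z'_t$ has length at most $c^2$.
It avoids $E$ for large $t$, and its image stays within distance $c^3+c$ of
$\gamma(t)$. So $d(\gamma(t),\gamma')\le c^3+c$ for all large $t$. This contradicts
Lemma \ref{lem divergence}.
\eproof

\section{Three counterexamples}\label{sec examples}
\begin{quote}
We show that none of the three hypotheses of Theorem \ref{th main}.$b$ can be
removed.
\end{quote}

\noindent
We will use twice the following remark. Let $\lambda$ be a smooth positive function
on a domain of $\CC$, and
\begin{equation}\label{eq glambda}
g=(1+\lambda^2)\,dx^2+\lambda^2\,dy^2 .
\end{equation}
The Christoffel symbols of $g$ satisfy $\Gamma^i_{11}+\Gamma^i_{22}=0$. So the
identity map is harmonic from the standard conformal structure to $g$.

\subsection{The degree condition}

The cigar $S_0=(\CC,\,|dz|^2/(1+|z|^2))$ is a plane of bounded geometry. The
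circles $|z|=r$ have bounded length and lie at distance $\log r+O(1)$ from the
origin as $r\to\infty$. The map $z\mapsto z^2$ from $S_0$ to itself is therefore
harmonic, Lipschitz and quasi-isometric. It is not injective.

\subsection{The Lipschitz condition}

\begin{prop}
There is a harmonic quasi-isometric map of degree $1$, between two planes of
bounded geometry, which is not injective.
\end{prop}

\proof
Let $h(z)=z\,e^{z^2-\bar z^2}$. In polar coordinates it reads
$(r,\theta)\mapsto(r,\theta+2r^2\sin2\theta)$. It has degree $1$, is a
diffeomorphism of the disk $B=\{r<1/2\}$, and is not injective on the circles of
radius $r>1/2$. On $\CC\setminus\{0\}$ it is harmonic for the cylindrical metric
$g_0=|dw|^2/|w|^2$, because $\log h=\log z+z^2-\bar z^2$. Its Hopf differential
$$
\Phi=4\,(z^{-1}+2z)(-2z)\,dz^2=-8\,(1+2z^2)\,dz^2
$$
extends holomorphically to $B$, without zeros.

On $B\setminus\{0\}$ one has $h^*g_0=\frac12\re\Phi+e\,|dz|^2$, with
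$e>\frac12|\Phi|$. Choose a smooth function $\tilde e>\frac12|\Phi|$ on $B$ that
equals $e$ for $r\ge1/4$. Let $g$ be the smooth metric on $\CC$ that equals $g_0$ for
$r\ge1/4$ and satisfies $h^*g=\frac12\re\Phi+\tilde e\,|dz|^2$ on $B$. It is complete
and has bounded geometry. In the natural coordinates of $\Phi$ on $B$, the metric
$h^*g$ has the form \eqref{eq glambda}. Hence $h:S_0\to(\CC,g)$ is harmonic
everywhere. It is quasi-isometric because it preserves each circle $|z|=r$.
\eproof

\subsection{The bounded geometry condition}

\begin{prop}
There is a harmonic quasi-isometric diffeomorphism from $\DD$ onto a Hadamard
surface with curvature $K\le-a^2<0$ which is not quasi-conformal.
\end{prop}

\proof
Realize $\DD$ as the strip $\{\zeta=x+iy,\ |y|<\pi/2\}$ with the metric
$g_{\rm hyp}=|d\zeta|^2/\cos^2y$. Let $g$ be the metric \eqref{eq glambda} with
$$
\lambda^2=\big(|\sin\zeta|^2+|e^{-\zeta^2}|^2\big)/\cos^2y ,
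$$
and let $h$ be the identity map. It is harmonic. Its dilatation
$\sqrt{1+\lambda^2}/\lambda$ is unbounded on the points $n\pi$, $n\in\ZZ$.

The function $\lambda\cos y$ is bounded, so $g\le C\,g_{\rm hyp}$. One also has
$g\ge C^{-1}g_{\rm hyp}$ outside the disks $|\zeta-n\pi|<1/2$. These disks have
bounded hyperbolic diameters and are at mutual distance at least $\pi-1$. It
follows that $h$ is quasi-isometric and that $g$ is complete.

Write $\lambda=\sinh\omega$. The curvature of $g$ is
$K=-\Delta\omega/(\sinh\omega\cosh\omega)$. The function $\log(\lambda\cos y)$ is
subharmonic, so $\Delta\log\lambda\ge1/\cos^2y$. Moreover $\omega$ is a convex
function of $\log\lambda$, with derivative $\tanh\omega$. Hence
$\Delta\omega\ge\tanh\omega/\cos^2y$, and
$K\le-\big((1+\lambda^2)\cos^2y\big)^{-1}\le-a^2$ for some $a>0$.
\eproof

\end{document}
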